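# Optimal discrepancy, large charge fluctuations and the freezing threshold of the planar Coulomb gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ameur and Romero proved that the planar Coulomb gas is uniformly separated and equidistributed when $\beta\gtrsim\log n$. We show that in this regime the discrepancy is of perimeter order, with no logarithmic loss, at all scales and up to the edge of an arbitrary droplet. For discs it is of order $\sqrt{\text{radius}}$ in root mean square. For all $\beta\ge\beta_0>0$ we prove the Jancovici–Lebowitz–Manificat law, with its exact constant, for deviations larger than the perimeter. We deduce the asymptotics of the largest discrepancy and the largest hole, and the conjectured necessity of the condition $\beta\gtrsim\log n$.

## 1. Introduction

### 1.1 Setting

Let $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous, finite on a set of positive capacity, and such that $\liminf_{z\to\infty}Q(z)/(2\log|z|)>1$. As in [AR], the Coulomb gas $(z_1,\dots,z_n)$ has density proportional to
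$$\prod_{j<k}|z_j-z_k|^{2\beta}\,e^{-\beta n\sum_jQ(z_j)} .$$
Throughout, $\beta=\beta_n\ge\beta_0$ for a fixed $\beta_0>0$, and
$$t=\frac{\log n}{\beta}.$$

Let $\sigma$ be the equilibrium measure and $S$ its support, the droplet. Let $\check Q=2\log|\cdot|*\sigma+\text{const}$, normalised so that $\check Q=Q$ quasi-everywhere on $S$. The coincidence set is $S^*=\{Q\le\check Q\}$. We write $\Delta$ for the standard Laplacian and use two hypotheses:

- **(H)** $Q\in C^{1,1}_{\rm loc}(\mathbb C)$ and $\Delta Q$ is bounded above.
- **(H′)** $Q$ is $C^{1,1}$ in a neighbourhood of $S^*$.

Hypothesis (H′) is weaker than (H), and weaker than the hypotheses of both main theorems of [AR]. Nothing is assumed about the shape of $S$. A *bulk disc* is a closed disc $K\subset\operatorname{int}S$ near which $Q$ is $C^2$ with $\Delta Q>0$.

We use microscopic coordinates $x_j=\sqrt n\,z_j$ and put
$$X=\sum_j\delta_{x_j},\qquad \mu=n\,\sigma(\cdot/\sqrt n),\qquad \nu=X-\mu,\qquad s_n=\min_{j\ne k}|x_j-x_k| .$$
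Thus $\nu(\Omega)$ is the discrepancy of $\Omega$. We write $B(p,L)$ for an open disc, $|E|$ for area, and $\operatorname{avg}_E$ for a mean value. Unless otherwise indicated, the constants $c,C,n_0$ depend only on $Q$ and $\beta_0$.

### 1.2 The best previous results

**Discrepancy for $\beta\gtrsim\log n$.** Suppose $Q$ is real-analytic and strictly subharmonic near a connected droplet with smooth boundary. Ameur and Romero [AR] bounded the discrepancy of discs of radius $L$ by $O(L^{5/3}\log L)$. Marceca and Romero [MR] improved this to
$$C\,\mathcal H^1(\partial\Omega)\sqrt{\log|\Omega|}\,\log(1+\log|\Omega|)$$
for translates of a window $\Omega$ with connected boundary, fixed as $n\to\infty$. They removed the logarithms for windows at microscopic distance at least $C\log n$ from the edge. Deeper in the bulk, Armstrong and Serfaty [AS] proved perimeter bounds for squares at any temperature.

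**Large charge fluctuations.** Jancovici, Lebowitz and Manificat [JLM] predicted the probability of a large discrepancy $d$ in a disc of radius $L$. The prediction is known in the determinantal case $\beta=1$ [Sh, FL], at the macroscopic scale [GN], and for a hierarchical model [NY]. For general $\beta$, Thoma [T1] proved the overcrowding upper bound for $d\gg L^2$. Leblé [L] proved hyperuniformity, and lists the general law as open.

**Separation and necessity.** For $\beta=c_0\log n$, [AR] gives $\liminf s_n\ge c\,e^{-3/(2c_0)}$ almost surely. For fixed $\beta$, Thoma [T1] showed that $s_n$ has order $n^{-1/(2\beta+2)}$. It is conjectured in [AR] that uniform separation forces $\beta\gtrsim\log n$. Necessity of this condition for equidistribution was proved in [AMR] for Gaussian ensembles on the line.

### 1.3 New results

**Theorem 1 (discrepancy).** *Assume (H′) and $n\ge n_0$. With probability at least $1-n^{-2}$, the following hold simultaneously for all bounded Borel sets $\Omega$, all $p\in\mathbb C$ and all $L\ge1$:*

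(a) $\ |\nu(\Omega)|\le C(1+t)\,\big|\{x:\operatorname{dist}(x,\partial\Omega)<1\}\big|$;

(b) $\ \big(\operatorname{avg}_{x\in B(p,L)}\nu(B(x,L))^2\big)^{1/2}\le C(1+t)\sqrt L$;

(c) $\ |\nu(B(p,L))|\le C\big(L+t^{1/3}L^{2/3}+t^{1/2}\big)$.

If $\beta\gtrsim\log n$ and $\partial\Omega$ is connected, (a) gives $|\nu(\Omega)|\lesssim1+\mathcal H^1(\partial\Omega)$. This removes the logarithms in [MR], the restriction to fixed windows, and the assumptions of analyticity, strict subharmonicity, connectedness and boundary regularity. The order $\sqrt L$ in (b) is that of Beck's lower bound [B] for arbitrary point sets, in which one also averages over radii.

For $a>0$ and $d\ge-a$ define
$$I(d,a)=\frac12\left|\int_a^{a+d}\frac{(a+d-y)^2}{y}\,dy\right|=\frac{|d|^3}{2}\int_0^1\frac{(1-s)^2}{a+sd}\,ds .$$
Then $I\sim|d|^3/(6a)$ for $|d|\ll a$, $I\sim\frac12d^2\log(d/a)$ for $d\gg a$, and $I(-a,a)=a^2/4$. Let $A(B,d)$ be the event $\{\nu(B)\ge d\}$ if $d>0$, and the event $\{\nu(B)\le d\}$ if $d<0$.

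**Theorem 2 (JLM law above the perimeter scale).** *Assume (H), and let $K$ be a bulk disc. Let $B=B(p,L)$ and $d\ge-\mu(B)$ depend on $n$, with*
$$p\in\sqrt nK,\qquad L\ge1,\qquad L^2+|d|=o(n),\qquad |d|/L\to\infty .$$
*Then, for every sequence $\beta_n\ge\beta_0$,*
$$\log\mathbb P(A(B,d))=-(1+o(1))\,\beta\,I(d,\mu(B)).$$

**Theorem 3 (extremes).** *Assume (H′), let $K$ be a bulk disc, and suppose $t\to\infty$. The following limits hold in probability.*

(a) *If $1\le L=o(t)$, then*
$$t^{-1}\sup_{p\in\sqrt nK}I\big(\nu(B(p,L)),\mu(B(p,L))\big)\to1 .$$
*The same holds with $\nu(B(p,L))$ replaced by its positive part.*

(b) $\ t^{-1/2}\sup\{\mu(B):B\text{ a disc centred in }\sqrt nK,\ X(B)=0\}\to2$.

For example, take $Q=|z|^2$ and discs centred in $\sqrt nK$.

- The largest hole has radius $\sim(4t)^{1/4}$.
- The fullest unit disc contains $\sim2\sqrt{t/\log t}$ points.
- For $t^{1/4}\ll L\ll t$, the largest discrepancy is $\sim(6tL^2)^{1/3}$.

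In general, a uniform $O(L)$ bound for discs holds when $L\gtrsim t$ and fails when $L=o(t)$.

**Theorem 4 (spacing, uniformly in $\beta$).** *Assume (H), $n\ge n_0$ and $0<s\le1$. With $\lambda=n(s/C)^{2\beta+2}$,*
$$\frac{\lambda}{1+\lambda}\,(1-e^{-c\beta n})\le\mathbb P(s_n<s)\le n(Cs)^{2\beta+2}.$$

The proof of Theorem 4 adapts Thoma's argument. What it adds is uniformity in $\beta$, which the conjecture requires.

**Corollary 5 (freezing threshold).** *Assume (H′) and that a bulk disc exists. Take independent samples for different $n$. The following are equivalent:*

1. $\liminf\beta_n/\log n>0$.
2. *Almost surely,* $\liminf s_n>0$.
3. *Almost surely,* $\lim_{L\to\infty}\limsup_{n\to\infty}\sup_pL^{-2}|\nu(B(p,L))|=0$.

*If $\beta_n=c_0\log n$, then almost surely $C^{-1}e^{-1/c_0}\le\liminf s_n\le Ce^{-1/c_0}$, with $C=C(Q)$.*

This proves the conjecture of [AR] under our standing assumption $\beta\ge\beta_0$. We do not address the JLM prediction for $|d|\lesssim L$.

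### 1.4 Method

We use the exchange identity for Lagrange polynomials [A1, A2, AR]. We also average particle positions over circles, an idea of Lieb developed in [L, T1, T2].

The new step is a two-sided maximum principle which bounds the smoothed electric field everywhere, using only an upper bound on the Laplacian of the external potential. The bound therefore survives perturbations that open holes in the droplet. This allows the standard method of tilting the potential, as in [J], to give sharp large deviations.

## 2. Preliminaries

We use the following facts from potential theory [ST, Ch. I; HM]. Under (H′),
$$d\sigma=(4\pi)^{-1}\Delta Q\,1_S\,dx,$$
the function $\check Q$ is continuous, and $Q\ge\check Q$ everywhere with equality on $S$. Conversely, a compactly supported probability measure $\sigma'$ of finite energy is the equilibrium measure if $Q-2\log|\cdot|*\sigma'$ equals its global minimum on $\operatorname{supp}\sigma'$.

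**Lemma 2.1.** *Assume (H′).*

(i) *If $W$ is an open neighbourhood of $S^*$, then $\mathbb P(\exists j:z_j\notin W)\le e^{-c_W\beta n}$ for large $n$.*

(ii) *There is a potential $\tilde Q$ satisfying (H), equal to $Q$ near $S^*$ and with the same equilibrium measure, whose gas is within $e^{-c\beta n}$ of that of $Q$ in total variation for large $n$.*

*Proof.* (i) This is the argument of [A2]. Given the other points, $z_1$ has density proportional to $e^{2\beta g}$, where $g=\log|P|-nQ/2$ and $P$ is a polynomial of degree $n-1$. The maximum principle off $S$ gives
$$g\le\max_Sg-n(Q-\check Q)/2.$$
The sub-mean inequality on a disc of radius $n^{-1/2}$ gives $e^{2\beta\max_Sg}\le ne^{C\beta}\int e^{2\beta g}$. Off $W$ we have $Q-\check Q\ge c\log(2+|z|)$. So the probability is at most $n^2e^{C\beta}\int(2+|z|)^{-c\beta n}dz$, which proves (i).

(ii) Let $0\le\chi\le1$ be a smooth cutoff, compactly supported where $Q$ is $C^{1,1}$ and equal to $1$ on a neighbourhood $W$ of $S^*$. Put
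$$\tilde Q=\chi Q+(1-\chi)(\check Q+1+|z|^2).$$
Since $\check Q$ is harmonic off $S$, (H) holds. Also $\tilde Q\ge\check Q$, with equality exactly on $S^*$, so the equilibrium measure is unchanged. The two gases agree when conditioned on $W^n$. Apply (i) to both. ∎

It therefore suffices to work under (H), provided we prove Theorem 1 with failure probability $O(n^{-3})$.

Put $b=2\beta$ and $V(x)=\frac n2Q(x/\sqrt n)$. The density of $(x_j)$ is proportional to
$$\prod_{j<k}|x_j-x_k|^b\,e^{-b\sum_jV(x_j)} .$$
A fixed dilation of the plane changes only the constants in our statements. So we assume $\Delta V\le1$, and $L\ge2$ in Theorems 1 and 3. We then have
$$V=\log|\cdot|*\mu+\text{const}+\zeta,\qquad \zeta\ge0,\qquad \zeta=0\text{ on }\Sigma:=\operatorname{supp}\mu,\qquad 0\le\mu\le\tfrac1{2\pi},$$
where we identify $\mu$ with its density.

Set
$$g(z)=\sum_k\log|z-x_k|-V(z),\qquad g_j(z)=\sum_{k\ne j}\log|z-x_k|-V(z).$$
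Given the other particles, $x_j$ has density proportional to $e^{bg_j}$. We repeatedly use the sub-mean inequality
$$v(z)\le\operatorname{avg}_{\partial B(z,r)}v+r^2/4\qquad\text{if }v+|\cdot|^2/4\text{ is subharmonic}.\tag{2.1}$$
It applies to $g_j$ and to $-\zeta$.

Finally, $I(d,a)$ increases with $|d|$ for each sign of $d$, and its integral formulas give
$$I(d,a)\asymp d^2\log(1+|d|/a),\qquad |d\,\partial_dI|+|a\,\partial_aI|\le CI.\tag{2.2}$$
Hence multiplying $d$ and $a$ by factors $1+O(\delta)$, within the domain of $I$, multiplies $I$ by $1+O(\delta)$.

## 3. A bound for the electric field

This section applies to any $V\in C^{1,1}_{\rm loc}$ with $\Delta V\le1$, $V-n\log|x|\to\infty$ and a finite partition function. Fix $\varepsilon\in(0,1]$. **The constants in this section depend only on $\beta_0$ and $\varepsilon$.**

Call an event $G$ *remote from $p$* if it is determined by the restriction of $X$ to $\mathbb C\setminus B(p,n^\varepsilon)$ and $\mathbb P(G)\ge n^{-10}$. The sure event is remote from every point. Other remote events are needed only for Theorem 3.

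Write $\langle x\rangle=1+|x|$ and $N_x=X(B(x,1))$.

**Lemma 3.1.** *If $G$ is determined by $X$ outside $B(x,9)$, then for all integers $k\ge0$,*
$$\mathbb E[N_x1_{N_x>k}1_G]\le e^{16b}2^{-bk}\,\mathbb E[X(B(x,9))1_G].\tag{3.1}$$
*Moreover, for every $x$,*
$$\mathbb EN_x\le C,\qquad \mathbb EN_x^2\le C\,\mathbb EX(B(x,9)).$$
*If $G$ is remote from $p$, then $\mathbb E[N_x\mid G]\le C\langle x-p\rangle^{1/\varepsilon}$ for every $x$.*

*Proof.* Fix $x_2,\dots,x_n$, and suppose at least $k$ of them lie in $B(x,1)$. Let $y\in B(x,1)$ and $4\le r\le8$. For each such $x_i$, the mean of $\log|\cdot-x_i|$ on $\partial B(y,r)$ is $\log r\ge\log|y-x_i|+\log2$. Applying (2.1) to the remaining terms of $g_1$ gives
$$g_1(y)\le\operatorname{avg}_{\partial B(y,r)}g_1-k\log2+16 .$$
Use Jensen's inequality on the annulus $4<|\cdot-y|<8$ and integrate in $y$:
$$\int_{B(x,1)}e^{bg_1}\le e^{16b}2^{-bk}\int_{B(x,9)}e^{bg_1}.$$
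Moving $x_1$ within $B(x,9)$ does not affect $G$. Integrating over the other particles and multiplying by $n$ proves (3.1).

Summing (3.1) over large $k$, and bounding the remaining terms by $\mathbb EN_x$, gives the bound for $\mathbb EN_x^2$.

Put $m(x)=\mathbb E[N_x\mid G]\le n$. Cover $B(x,9)$ by boundedly many unit discs, and take $k=k_0(\beta_0)$ large in (3.1). Wherever (3.1) applies, we get
$$m(x)\le k_0+\tfrac12\sup_{|y-x|\le9}m(y).$$
For the sure event this gives $m\le2k_0$. If $G$ is remote from $p$ and $|x-p|\le n^\varepsilon/2$, iteration gives
$$m(x)\le2k_0+n2^{-\lfloor n^\varepsilon/18\rfloor}\le C.$$
For all other $x$ we have $m(x)\le n\le(2|x-p|)^{1/\varepsilon}$. ∎

Let $\kappa=3+10/\varepsilon$ and $\omega(x)=\langle x\rangle^{-\kappa}$. Define
$$Y_p=\sum_j\omega(x_j-p)\int\omega(z-p)\,e^{b(g_j(z)-g_j(x_j))}\,dz,$$
$$\Gamma(p)=1+X(B(p,4))+b^{-1}\log_+Y_p .$$

**Lemma 3.2.** *If $G$ is remote from $p$, then $\mathbb E[\Gamma(p)\mid G]\le C$. Moreover,*
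$$\mathbb P\Big(\sup_{p\in\mathbb C}\Gamma(p)>C(1+t)\Big)\le n^{-3}.$$

*Proof.* The factor $e^{b(g_j(z)-g_j(x_j))}$ is the ratio of Gibbs densities when $x_j$ is replaced by $z$. Exchanging the integration variables $x_j$ and $z$ therefore gives, for symmetric $\Phi\ge0$,
$$\mathbb E\sum_j\int\Phi(x_j,z)\,e^{b(g_j(z)-g_j(x_j))}dz=\mathbb E\sum_j\int\Phi(x_j,z)\,dz.\tag{3.2}$$
If $\Phi$ vanishes outside $B(p,n^\varepsilon)^2$, we may insert $1_G$ on both sides.

Split $Y_p=Y'+Y''$, where $Y'$ is the contribution of $x_j,z\in B(p,n^\varepsilon)$. By (3.2) and Lemma 3.1,
$$\mathbb E[Y'\mid G]\le C\int\langle x\rangle^{1/\varepsilon-\kappa}dx\le C,\qquad \mathbb EY''\le Cn^{\varepsilon(2-\kappa)}\le C\,\mathbb P(G).$$
Thus $\mathbb E[Y_p\mid G]\le C$. With Lemma 3.1, this proves the first claim.

For $|p'-p|<1$ we have $Y_p\le4^\kappa Y_{p'}$. So (3.2) gives
$$\mathbb E\sup_pY_p\le C\,\mathbb E\int Y_{p'}\,dp'\le Cn.$$
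Similarly, by (3.1),
$$\mathbb P\Big(\sup_pX(B(p,\tfrac12))>k\Big)\le C\int\mathbb P(N_x>k)\,dx\le Cn\,e^{16b}2^{-bk}.$$
The second claim follows from Markov's inequality and the choice $k=\lceil C(1+t)\rceil$. ∎

Fix a smooth radial probability density $\phi$ supported in $B(0,1/4)$, and put
$$U=\phi*\log|\cdot|*\nu .$$
Then $U$ is smooth, tends to $0$ at infinity, and satisfies $\Delta U=2\pi\,\phi*\nu$.

**Proposition 3.3.** *For every configuration of distinct points and all $p,y\in\mathbb C$,*
$$\sup_{B(p,1)}|\nabla U|\le C\,\Gamma(p),\tag{3.3}$$
$$|U(y)-U(p)|\le C\big(\Gamma(p)+\Gamma(y)+\log\langle y-p\rangle\big).\tag{3.4}$$

*Proof.* Translate so that $p=0$, and write $\Gamma=\Gamma(0)$.

*Step 1: a common reference level.* By (2.1) and Jensen's inequality on $B(z,1)$,
$$e^{b(g_j(z)-g_j(x_j))}\le e^b2^\kappa\langle z\rangle^\kappa\langle x_j\rangle^\kappa\,Y_0 .$$
Also $|z-x_j|\le\langle z\rangle\langle x_j\rangle$. With $C_1=1+\kappa/(2\beta_0)$, we obtain for all $j$ and $z$
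$$g(z)\le g_j(x_j)+C_1\log\langle x_j\rangle+C\Gamma+C_1\log\langle z\rangle .$$
Let $c_*=\min_j\big(g_j(x_j)+C_1\log\langle x_j\rangle\big)$. Then
$$g(z)\le c_*+C\Gamma+C_1\log\langle z\rangle\qquad(z\in\mathbb C).\tag{3.5}$$
The mean of $\log|\cdot|$ on the unit disc is $-1/2$, so (2.1) also gives
$$\operatorname{avg}_{B(x_j,1)}g\ge g_j(x_j)-1\ge c_*-1-C_1\log\langle x_j\rangle.\tag{3.6}$$

*Step 2: bounds near the charges.* Let $w=\phi*(g+\zeta)-c_*$, which differs from $U$ by a constant. We claim that, with $\alpha=C\Gamma$ and some constant $C_2>0$, for both signs,
$$\pm w(z)\le\alpha+C_2\log_+|z|\qquad\text{wherever }\pm\Delta w(z)<0.\tag{3.7}$$

If $\Delta w(z)<0$, then $z$ is within $1/4$ of some $z'\in\Sigma$. Since $\zeta\ge0$ and $\zeta(z')=0$, applying (2.1) to $-\zeta$ gives
$$\phi*\zeta(z)\le C\operatorname{avg}_{B(z',1)}\zeta\le C.$$
Now (3.5) gives the upper bound for $w(z)$.

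If $\Delta w(z)>0$, then $z$ is within $1/4$ of some $x_j$. Let $T=c_*+C\Gamma+C_1\log(2\langle x_j\rangle)$. By (3.5), $T-g\ge0$ on $B(x_j,1)$. By (3.6), its mean there is at most $C(\Gamma+\log\langle x_j\rangle)$. Hence
$$\phi*(T-g)(z)\le C(\Gamma+\log\langle z\rangle).$$
Since $T\ge c_*$ and $\zeta\ge0$, this gives the lower bound for $w(z)$.

*Step 3: the maximum principle.* For both signs and all $z$,
$$\pm w(z)\le\max\Big\{\alpha,\ \max_{\overline B(0,1)}(\pm w)\Big\}+C_2\log_+|z|.\tag{3.8}$$
Indeed, the open set where this fails is disjoint from $\overline B(0,1)$, and it is bounded because $w$ is bounded. On this set $\pm\Delta w\ge0$, by (3.7). So the difference of the two sides of (3.8) is positive and subharmonic there, and vanishes on the boundary. The set is therefore empty.

*Step 4: proof of (3.3).* Choose the sign for which $\pm w(0)\ge0$. By (3.8), the function
$$v=\max_{\overline B(0,1)}(\pm w)+\alpha+C_2\log3\mp w$$
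is nonnegative on $B(0,3)$. It is at most $C\Gamma$ at some point of $\overline B(0,1)$, and $|\Delta v|\le C\Gamma$ on $B(0,3)$.

Write $v$ as a harmonic function plus the Newtonian potential of $1_{B(0,3)}\Delta v$. That potential is $O(\Gamma)$ in $C^1(B(0,3))$. Harnack's inequality, applied to the harmonic part plus $C\Gamma$, gives $v\le C\Gamma$ on $B(0,2)$. The interior gradient estimate then gives $|\nabla v|\le C\Gamma$ on $B(0,1)$.

*Step 5: proof of (3.4).* Write $w_\pm=\max(\pm w,0)$. By (3.8) and (3.3),
$$w_+(y)\le w_+(0)+C(\Gamma(0)+\log\langle y\rangle).$$
We have $\log_+|z|\le\log_+|z-y|+\log\langle y\rangle$. So (3.7), and hence (3.8), also holds for the same $w$ with centre $y$ and with $\alpha+C_2\log\langle y\rangle$ in place of $\alpha$. Using (3.3) at $y$, we get
$$w_-(0)\le w_-(y)+C(\Gamma(0)+\Gamma(y)+\log\langle y\rangle).$$
Adding the two inequalities bounds $w(y)-w(0)=U(y)-U(0)$ from above. Exchanging the two points finishes the proof. ∎

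**Corollary 3.4.** *For every bounded Borel function $f$ of compact support,*
$$|\nu(f)|\le C\int\Gamma(x)\operatorname{osc}_{B(x,1)}f\,dx.\tag{3.9}$$

*Proof.* Integration by parts gives
$$\nu(f*\phi*\phi)=-\frac1{2\pi}\int\nabla(f*\phi)\cdot\nabla U.$$
Since $|\nabla(f*\phi)(x)|\le C\operatorname{osc}_{B(x,1)}f$, this term is controlled by (3.3). For the remainder,
$$|f-f*\phi*\phi|(y)\le\operatorname{avg}_{x\in B(y,1/2)}\operatorname{osc}_{B(x,1)}f.$$
Integrate this against $X+\mu$, and use $(X+\mu)(B(x,1/2))\le\Gamma(x)$. ∎

Now suppose only that $\Delta V\le M$, where $M\ge1$. Dilation by $\sqrt M$ reduces to the case $M=1$ and preserves remoteness. So if $G$ is remote from every point within distance $1$ of $\operatorname{supp}f$, then
$$\mathbb E\big[|\nu(f)|\ \big|\ G\big]\le C[f]_M,\qquad [f]_M:=M\int\operatorname{osc}_{B(x,M^{-1/2})}f\,dx,\tag{3.10}$$
with $C$ independent of $M$ and $V$. For $f\in C^1$, and for discs of radius $L\ge1$,
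$$[f]_M\le2\sqrt M\int\sup_{B(x,1)}|\nabla f|\,dx,\qquad [1_{B(p,L)}]_M\le C\sqrt M\,L.\tag{3.11}$$

## 4. Proof of Theorem 1(a) and (b)

Take $\varepsilon=1$. Part (a) follows from Lemma 3.2 and (3.9) with $f=1_\Omega$.

For (b), let $\chi=1_{B(0,L)}$. By Lemma 3.2, it suffices to prove the deterministic inequality
$$\|\nu*\chi\|_{L^2(B(p,L))}\le C\sqrt L\,\mathcal N,\qquad \mathcal N:=\|\Gamma\|_{L^2(B(p,4L))}.\tag{4.1}$$
Put $\phi_r=r^{-2}\phi(\cdot/r)$ and $\tilde\nu=\nu*\phi$. We have
$$\tilde\nu*\phi_r(x)=\frac1{2\pi}\int(U(y)-U(x))\,\Delta\phi_r(x-y)\,dy .$$
So (3.4) gives, for $1\le r\le L$,
$$\|\tilde\nu*\phi_r\|_{L^2(B(p,3L))}\le Cr^{-2}\log(2r)\,\mathcal N.\tag{4.2}$$

Let $\rho$ be the power of $2$ in $(L/2,L]$. Telescoping over dyadic $r$ gives
$$\nu*\chi=(\chi-\chi*\phi*\phi*\phi)*\nu+\sum_{1\le r<\rho}\big[\chi*(\phi_r-\phi_{2r})\big]*\big[\tilde\nu*(\phi_r+\phi_{2r})\big]+[\chi*\phi_\rho]*[\tilde\nu*\phi_\rho].$$
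In each term the first factor is supported in $B(0,2L)$. To estimate the term on $B(p,L)$, we may therefore restrict the second factor to $B(p,3L)$.

The Bessel bound $|\hat\chi(\xi)|\le C\min(L^2,\sqrt L\,|\xi|^{-3/2})$ shows that the Fourier transform of $\chi*(\phi_r-\phi_{2r})$ is bounded by $C\sqrt L\,r^{3/2}$. Likewise, that of $\chi*\phi_\rho$ is bounded by $C\sqrt L\,\rho^{3/2}$. By Plancherel and (4.2), all terms except the first contribute at most
$$C\sqrt L\,\mathcal N\sum_{r\ge1\text{ dyadic}}r^{-1/2}\log(2r)\le C\sqrt L\,\mathcal N .$$

For the first term, $|\hat\chi\,(1-\hat\phi^3)|^2\le CL(1+|\xi|^2)^{-3/2}$. The function $(1+|\xi|^2)^{-3/2}$ is a positive multiple of the Fourier transform of $e^{-|x|}$. With $\nu'=\nu|_{B(p,3L)}$, the squared norm of the first term is therefore at most
$$CL\iint e^{-|x-y|}\,d\nu'(x)\,d\nu'(y)\le CL\int|\nu'|(B(x,1))^2dx\le CL\,\mathcal N^2 .$$
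This proves (4.1). ∎

## 5. Large deviations

### 5.1 Laplace transforms

For compactly supported $f\in C^{1,1}$, let $\mathcal E(f)=\frac1{4\pi}\int|\nabla f|^2$. For $0\le\tau\le1$, let $\mathbb P_\tau$, $\mu_\tau$ and $\zeta_\tau$ be the objects associated with the potential $V-\tau f$. Thus $d\mathbb P_\tau\propto e^{b\tau\nu(f)}d\mathbb P$. The symbol $\nu$ still means $X-\mu$.

**Proposition 5.1.** *If $M\ge1+\|\Delta f\|_\infty$, then*
$$\log\mathbb Ee^{b\nu(f)}\le b\,\mathcal E(f)+Cb\,[f]_M .$$

*Proof.* Let $\psi=\log|\cdot|*(\mu_\tau-\mu)$, so that $\zeta_\tau-\zeta=-\tau f-\psi+\text{const}$. We have
$$\int(\zeta_\tau-\zeta)\,d(\mu_\tau-\mu)=-\int\zeta\,d\mu_\tau-\int\zeta_\tau\,d\mu\le0 .$$
After integration by parts, this reads $\|\nabla\psi\|_2^2\le-\tau\int\nabla f\cdot\nabla\psi$. Hence $\|\nabla\psi\|_2\le\tau\|\nabla f\|_2$, and
$$(\mu_\tau-\mu)(f)=-\frac1{2\pi}\int\nabla f\cdot\nabla\psi\le2\tau\mathcal E(f).$$
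By (3.10) for the potential $V-\tau f$,
$$\frac d{d\tau}\log\mathbb Ee^{b\tau\nu(f)}=b\,\mathbb E_\tau\nu(f)\le2b\tau\mathcal E(f)+Cb[f]_M .$$
Integrate over $[0,1]$. ∎

### 5.2 Test functions

Let $\theta$ range over a fixed compact subset of $(0,\infty)$, on which constants may depend. Let $B=B(p,L)$ with $L\ge1$, and put $a=\theta L^2$. Let $d\ge-a$ satisfy $m:=|d|\ge L$.

Define $h_0(y)=a+d-y$ for $y$ between $a$ and $a+d$, and $h_0(y)=0$ for other $y\ge0$. This function has a jump at $a$. Fix a small $\delta>0$ and put $\eta=\delta\min(a,m)$. We make $h_0$ continuous by linear interpolation on an interval of length $\eta$ with endpoint $a$, in one of two ways.

- The **inner** profile $h$ uses the interval on the side of $a+d$. Then $h(a)=0$, and $h$ lies between $0$ and $h_0$.
- The **outer** profile $h$ uses the interval on the other side. Then $h(a)=d$ and $h'\ge-1$.

In both cases set
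$$f(x)=\int_{\theta|x-p|^2}^\infty h(y)\,\frac{dy}{2y}.$$
Then $f$ is $C^{1,1}$ and compactly supported. With $h$ and $h'$ evaluated at $\theta|x-p|^2$,
$$|\nabla f|=\frac{|h|}{|x-p|},\qquad -\frac{\Delta f}{2\pi}=\frac\theta\pi\,h' .$$
In particular $\mathcal E(f)=\frac14\int h^2\,dy/y$, while $I(d,a)=\frac12\int h_0^2\,dy/y$. The interpolation changes the integral by at most $2m^2\eta/a$. By (2.2),
$$b\,\mathcal E(f)=(1+O(\delta))\,\beta I(d,a).\tag{5.1}$$

In Proposition 5.1 we may take $M=C\delta^{-1}\max(1,m/a)$. We claim that
$$[f]_M\le C_\delta\frac{m^2}L\le\frac{C_\delta\,I(d,a)}{\log(1+m/L)}.\tag{5.2}$$
First, $|\nabla f(x)|\le Cm/\max(L,|x-p|)$. For $d<0$ this uses that $(y-a-d)/\sqrt y$ is increasing in $y$.

If $m\le a$, the $1$-neighbourhood of $\operatorname{supp}\nabla f$ has area $O(m+L)=O(m)$, and $M\le C_\delta$. If $m>a$, the support has radius $O(\sqrt m)$, so the integral in (3.11) is $O(m^{3/2})$, while $\sqrt M\le C_\delta\sqrt m/L$. In both cases (3.11) gives the first inequality in (5.2). The second follows from (2.2) and $L\log(1+m/L^2)\ge\log(1+m/L)$.

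### 5.3 The upper bound

**Proposition 5.2.** *Suppose $\mu\le\theta/\pi$ on $\{x:\theta|x-p|^2\le a+m\}$. Then*
$$\mathbb P(A(B,d))\le\exp\big(-(1-o(1))\,\beta I(d,a)\big)$$
*as $m/L\to\infty$, uniformly in the other parameters.*

*Proof.* Use the inner profile. Then $f(p)$ has the sign of $d$, and $f-f(p)1_B\ge0$. On $A(B,d)$, therefore,
$$\nu(f)\ge f(p)\,d-\frac\theta\pi\int\big(f-f(p)1_B\big)=\frac12\int h(y)\,(a+d-y)\,\frac{dy}y\ge2\mathcal E(f).$$
By Markov's inequality and Proposition 5.1,
$$\mathbb P(A(B,d))\le\exp(-b\mathcal E(f)+Cb[f]_M).$$
Apply (5.1) and (5.2), letting first $m/L\to\infty$ and then $\delta\to0$. ∎

**Proof of Theorem 1(c).** Proposition 5.2 applies to every disc with $\theta=1/2$. In that case $A(B,d)$ is empty for $d<-a$. Hence, for all $p\in\mathbb C$, $L\ge1$ and $m\ge CL$,
$$\mathbb P\big(|\nu(B(p,L))|\ge m\big)\le2\exp\big(-c\beta m^2\log(1+m/L^2)\big).\tag{5.3}$$
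For $m=C'(L+t^{1/3}L^{2/3}+t^{1/2})$ with $C'$ large, this is at most $2n^{-6}$. Take a union bound over the $O(n^3)$ discs with centre in $\mathbb Z^2\cap B(0,3n)$ and integer radius at most $2n$.

By Lemma 2.1, we may assume that $\nu$ is supported in $B(0,C\sqrt n)$. A disc of radius $2\le L\le n$ meeting this set lies between two of the listed discs, whose radii differ from $L$ by at most $2$. Their $\mu$-masses differ by $O(L)$, so the bound transfers. For $L>n$, use $|\nu(B)|\le n$. ∎

### 5.4 The lower bound

We prove a conditional version, which will also give Theorem 3.

**Proposition 5.3.** *In the setting of Theorem 2, write $I=I(d,\mu(B))$ and fix $\varepsilon\in(0,1]$. Suppose that one of the following holds:*

- *$G$ is the sure event;*
- *$G$ is determined by $X$ outside $B(p,2n^\varepsilon)$, $\mathbb P(G)\ge n^{-2}$, and $\beta I\le\log n$.*

*Then $\mathbb P(A(B,d)\mid G)\ge\exp(-(1+o(1))\beta I)$.*

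*Proof.* Put $m=|d|$. Choose $\rho=o(\sqrt n)$ with $\rho^2/(L^2+m)\to\infty$. For large $n$ we have $B(p,\rho)\subset\Sigma$, and the density of $\mu$ is constant there up to a factor $1+o(1)$. Let $\theta/\pi$ be its infimum on this disc. Then $a=\theta L^2\sim\mu(B)$.

Fix a small $\delta>0$ and put $d'=\max((1+\delta)d,-a)$. Let $f$ be the outer test function for $d'$. By (2.2), (5.1) and (5.2),
$$b\mathcal E(f)=(1+O(\delta)+o(1))\beta I,\qquad [f]_M=o(I).$$
Also $\sqrt M\,L\le C_\delta(L+\sqrt m)=o(m)$.

*Step 1: the tilted equilibrium measure.* Since $h'\ge-1$, the measure $\mu-\tau\Delta f/(2\pi)$ is nonnegative. It has mass $n$, is supported in $\Sigma$, and has potential $\log|\cdot|*\mu-\tau f$. It is therefore $\mu_\tau$. In particular,
$$(\mu_\tau-\mu)(f)=2\tau\mathcal E(f),\qquad (\mu_1-\mu)(B)=h(a)=d'.$$

*Step 2: $G$ stays remote.* This needs checking only in the second case. There, $L\le m$ and (2.2) give $m\le CI\le C\log n$. So $\operatorname{supp}f$ and $4B:=B(p,4L)$ lie in $B(p,n^\varepsilon-1)$ for large $n$. By Cauchy–Schwarz and Proposition 5.1,
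$$\mathbb P_\tau(G)\ge\frac{\mathbb P(G)^2}{\mathbb Ee^{b\tau\nu(f)}\ \mathbb Ee^{-b\tau\nu(f)}}\ge n^{-4}e^{-3\beta I}\ge n^{-10}.$$
Thus in both cases (3.10) applies under every $\mathbb P_\tau$ to $f$, $1_B$ and $1_{4B}$.

*Step 3: change of measure.* We have
$$\log\mathbb E[e^{b\nu(f)}\mid G]=b\int_0^1\mathbb E_\tau[\nu(f)\mid G]\,d\tau\ge b\mathcal E(f)-Cb[f]_M .$$
Let $F$ be the event on which
$$\nu(f)\le2\mathcal E(f)+C[f]_M,\qquad|\nu(B)-d'|\le C\sqrt M L,\qquad X(4B)\le\mu_1(4B)+C\sqrt M L .$$
For large $C$, Markov's inequality gives $\mathbb P_1(F\mid G)\ge1/2$. Therefore
$$\mathbb P(F\mid G)=\mathbb E[e^{b\nu(f)}\mid G]\ \mathbb E_1[1_Fe^{-b\nu(f)}\mid G]\ge e^{-(1+O(\delta)+o(1))\beta I}.\tag{5.4}$$
If $d'=(1+\delta)d$, then $F\subset A(B,d)$ for large $n$.

*Step 4: emptying the disc.* In the remaining case $d'=-a$. Then $m\asymp L^2\to\infty$ and $I\asymp L^4$. On $F$ we have $X(4B)\le CL^2$ and $X(B)\le j_0$, for a deterministic $j_0=o(L^2)$.

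For $y\in B$, apply (2.1) and Jensen's inequality on the annulus $2L<|\cdot-y|<3L$. Integrating in $y$ gives
$$\int_Be^{bg_1}\le e^{3bL^2}\int_{4B\setminus B}e^{bg_1}.$$
Let $P_{j,N}=\mathbb P(X(B)=j,\ X(4B)=N,\ G)$. Moving a particle within $4B$ does not affect $G$, so exchangeability gives
$$jP_{j,N}\le e^{3bL^2}(N-j+1)P_{j-1,N}.$$
Hence $P_{j,N}\le\binom Nje^{3bL^2j}P_{0,N}$. Summing over $j\le j_0$ and $N\le CL^2$,
$$\mathbb P(F\mid G)\le2^{CL^2}e^{3bL^2j_0}\,\mathbb P(X(B)=0\mid G)=e^{o(\beta I)}\,\mathbb P(X(B)=0\mid G).$$
Finally $\{X(B)=0\}\subset A(B,d)$, because $d\ge-\mu(B)$.

In both cases, the lower bound in (5.4) holds for $\mathbb P(A(B,d)\mid G)$. Let $\delta\to0$. ∎

**Proof of Theorem 2.** The lower bound is Proposition 5.3 for the sure event. For the upper bound, apply Proposition 5.2 with $\theta/\pi$ equal to the supremum of the density on the disc $B(p,\rho)$ above. Then $a\ge\mu(B)$ and $a\sim\mu(B)$, so (2.2) completes the proof. ∎

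Theorem 2 and Proposition 5.3 hold along arbitrary sequences of admissible data. Their error terms are therefore uniform over the families used below.

## 6. Proof of Theorem 3

Fix $\gamma>0$. Consider pairs $(B,d)$, where $B=B(p,r)$, $p\in\sqrt nK$ and $I(d,\mu(B))=\gamma t$, of three types:

1. $r=L$ and $d>0$;
2. $r=L$ and $d<0$;
3. $d=-\mu(B)$, so that $\mu(B)=2\sqrt{\gamma t}$ and $r\asymp t^{1/4}$.

Pairs of types 1 and 3 exist for every $p$. In all cases $r=o(t)$ and $\gamma t\le C|d|^3/r^2$, so $|d|/r\to\infty$. Also $|d|=O(t)$ by (2.2). Hence Theorem 2 applies, with $\beta I=\gamma\log n$.

By monotonicity of $I$, it suffices to prove the following two claims.

**If $\gamma>1$, then with probability tending to one, none of these events $A(B,d)$ occurs.**

Let $\eta=1/\log n$, and take an $\eta$-net of $\sqrt nK$ with $O(n\log^2n)$ points. Fix a net point $p'$ and a type, and consider all pairs of that type with $|p-p'|\le\eta$.

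For types 1 and 2, each event $A(B,d)$ implies the single event
$$A\big(B(p',L\pm\eta),\ \pm(\inf|d|-CL\eta)\big),$$
where $\pm$ is the sign of $d$ and the infimum is over these pairs. For type 3, each event implies that $B(p',\inf r-\eta)$ is empty.

By (2.2) and Theorem 2, the implied event has probability at most $n^{-\gamma+o(1)}$. A union bound over the net proves the claim.

**If $\gamma<1$, then with probability tending to one, some event of type 1 and some event of type 3 occur.**

Fix one of these two types, and choose $\varepsilon>0$ with $\gamma+2\varepsilon<1$. Take $N\asymp n^{1-2\varepsilon}$ points $p_i\in\sqrt nK$ at mutual distance at least $3n^\varepsilon$. Let $A_i$ be the event of the chosen type at $p_i$, and put $G_i=\bigcap_{j<i}A_j^c$. The radii are $O(\log n)$, so $G_i$ is determined by $X$ outside $B(p_i,2n^\varepsilon)$.

Suppose that $\mathbb P(G_{N+1})\ge n^{-2}$. Then Proposition 5.3 applies to every $G_i$, and
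$$\mathbb P(G_{N+1})=\prod_{i\le N}\big(1-\mathbb P(A_i\mid G_i)\big)\le\exp\big(-Nn^{-\gamma-o(1)}\big).$$
For large $n$ this is less than $n^{-2}$, a contradiction. Hence $\mathbb P(G_{N+1})<n^{-2}$. ∎

## 7. Spacing and the freezing threshold

**Proof of Theorem 4, upper bound.** We may assume $s\le1/8$. For $y\in B(x_2,s)$, average over the circles $\partial B(y,r)$ with $1/4<r<1/2$. As in Lemma 3.1,
$$g_1(y)\le\operatorname{avg}_{\partial B(y,r)}g_1+\log(4s)+1 .$$
Jensen's inequality and integration in $y$ give
$$\mathbb P(|x_1-x_2|<s)\le(Cs)^{b+2}\,\mathbb P(|x_1-x_2|<1).$$
By Lemma 3.1, the expected number of pairs at distance less than $1$ is at most $C\int\mathbb EN_x^2\,dx\le Cn$. Sum over pairs.

**Lower bound.** We use a form of Thoma's mimicry argument [T1]. Let $E_{jk}$ be the event that $|x_j-x_k|<s/2$ and that the particles other than $x_k$ are at mutual distance at least $s$. On $E_{jk}$, the pair $\{j,k\}$ is the only pair at distance less than $s/2$. Hence
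$$\sum_{j\ne k}\mathbb P(E_{jk})\le2\,\mathbb P(s_n<s).$$

Fix $x_3,\dots,x_n$ at mutual distance at least $s$. Let $W$ be the set of points at distance at least $s$ from all of them. The conditional density of $(x_1,x_2)$ is proportional to $|x_1-x_2|^bF(x_1)F(x_2)$, where $b^{-1}\log F$ satisfies (2.1).

For any $R$, the inequality $2F(x)F(y)\le F(x)^2+F(y)^2$ gives
$$\iint_{x,y\in W,\ |x-y|\le R}|x-y|^bF(x)F(y)\,dx\,dy\le\pi R^{b+2}\int_WF^2 .$$
On the other hand, (2.1) and Jensen's inequality give
$$\int_W\int_{B(x,s/2)}|x-y|^bF(x)F(y)\,dy\,dx\ge e^{-b}\,\frac{2\pi(s/2)^{b+2}}{b+2}\int_WF^2 .$$
Therefore
$$\mathbb P(s_n\ge s,\ |x_1-x_2|\le R)\le(C_R/s)^{b+2}\,\mathbb P(E_{12}).$$

By Lemma 2.1, all particles lie in $B(0,C\sqrt n)$ except with probability $e^{-c\beta n}$. When they do, a comparison of areas shows that at least $n/2$ particles have a neighbour within a fixed distance $R=R(Q)$. Summing the last inequality over ordered pairs gives
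$$\frac n2\Big(1-\mathbb P(s_n<s)-e^{-c\beta n}\Big)\le2(C_R/s)^{b+2}\,\mathbb P(s_n<s).$$
Rearranging proves the theorem. ∎

**Proof of Corollary 5.** The error in Lemma 2.1(ii) is summable in $n$, so we may assume (H).

Suppose $\beta_n\ge c_0\log n$ for large $n$. Then $t$ is bounded, so Theorem 1 and the Borel–Cantelli lemma give statement 3. If $Cs<e^{-1/c_0}$, the upper bound in Theorem 4 is summable. This gives statement 2, with $\liminf s_n\ge C^{-1}e^{-1/c_0}$.

Suppose instead that statement 1 fails, so that $t\to\infty$ along a subsequence. Along it, $\lambda\to\infty$ in Theorem 4 for each fixed $s$, so $s_n\to0$ in probability. By Theorem 3(b), the largest $\mu$-mass of an empty disc centred in $\sqrt nK$ tends to infinity in probability. Both limits hold almost surely along a further subsequence. Thus, almost surely, $\liminf s_n=0$, and for every $L$,
$$\limsup_{n}\sup_pL^{-2}|\nu(B(p,L))|\ge\tfrac14\min_K\Delta Q>0 .$$
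So statements 2 and 3 both fail.

Finally, let $\beta_n=c_0\log n$. Since $\beta_n\ge1$ eventually, the constants depend only on $Q$. Put $s=Ce^{-1/c_0}$, with $C$ as in Theorem 4. If $s\le1$, then $\lambda=e^{-2/c_0}/n$, which is not summable. The second Borel–Cantelli lemma gives $\liminf s_n\le s$ almost surely. If $s>1$, the comparison of areas above shows that almost surely $s_n\le R\le Rs$ for all large $n$. ∎
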